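# Sharp counting and removal lemmas in sparse graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every cycle, we determine up to a constant factor the eigenvalue condition under which the sparse counting lemma holds in a pseudorandom graph. For every odd cycle we do the same for the removal lemma. In particular, the condition $\beta\le cp^3n$ in the triangle removal lemma of Kohayakawa, Rödl, Schacht and Skokan is best possible and cannot be replaced by $\beta\le cp^2n$. The same exponent is optimal for the stability theorem and for Roth's theorem relative to Fourier-uniform sets. We also give a short proof of the counting KŁR conjecture of Gerke, Marciniszyn and Steger for all graphs.

## 1. Introduction

Allen, Böttcher, Lada and Mergoni Cecchelli [1] recently proved an optimal counting lemma for subgraphs of random graphs. They end with two open directions: sharp bounds when the host graph is only pseudorandom, and the Gerke–Marciniszyn–Steger conjecture. We settle the first for all cycles and the second in full.

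An *$(n,d,\lambda)$-graph* is a $d$-regular graph on $n$ vertices whose nontrivial eigenvalues have absolute value at most $\lambda$. We write $p=d/n$. Such a graph is $(p,\lambda)$-jumbled, where *$(p,\beta)$-jumbled* means that $|e(X,Y)-p|X||Y||\le\beta\sqrt{|X||Y|}$ for all vertex sets $X,Y$.

The *$p$-density* of a pair $(U,U')$ is $e(U,U')/(p|U||U'|)$. The pair is *$(\varepsilon,p)$-regular* if its $p$-density changes by at most $\varepsilon$ on passing to subsets of relative size at least $\varepsilon$. Given disjoint sets indexed by $V(H)$, a copy of $H$ is *canonical* if each vertex lies in its own set.

### What was known

Kohayakawa, Rödl, Schacht and Skokan [16] proved the triangle removal lemma in $(p,\beta)$-jumbled graphs with $\beta\le cp^3n$. Triangles already appear when $\beta\le cp^2n$, and Alon's triangle-free graphs [2] show that this is tight. Whether $\beta\le cp^2n$ suffices for removal has remained open. It is Problem 3.3 in Conlon's 2026 survey [7], which also asks the corresponding question for stability.

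Conlon, Fox and Zhao [8] proved (one-sided) counting lemmas and removal lemmas for all graphs under conditions of the form $\beta\le cp^{\kappa}n$. The table lists the exponents $\kappa$ for cycles.

| Cycle | Known obstruction [2, 3] | Known to suffice [8] | Sharp exponent $\kappa_k$ (this paper) |
|---|---|---|---|
| $C_3$ | $2$ | $3$ | $3$ |
| $C_k$, odd $k\ge5$ | $1+\frac1{k-2}$ | $1+\frac1{k-3}$ | $1+\frac2{2k-5}$ |
| $C_4$ | | $2$ | $2$ |
| $C_k$, even $k\ge6$ | | $1+\frac1{k-4}$ | $1+\frac1{k-3}$ |

### New results

For $k\ge3$, put $\kappa_k=1+\frac{2}{2k-5}$ if $k$ is odd and $\kappa_k=1+\frac1{k-3}$ if $k$ is even.

**Theorem 1 (counting).** Let $k\ge3$.

**(a)** For every $\delta>0$ there is $\varepsilon>0$ such that for every $\eta>0$ there is $c>0$ with the following property. Let $G$ be a subgraph of an $(n,d,\lambda)$-graph with $\lambda\le cp^{\kappa_k}n$. Let $U_i$, $i\in\mathbb Z_k$, be disjoint sets of size at least $\eta n$, with $(U_i,U_{i+1})$ being $(\varepsilon,p)$-regular in $G$ of $p$-density $d_i$. Then the number of canonical $k$-cycles in $G$ is $(d_1\cdots d_k\pm\delta)\,p^k\prod_i|U_i|$.

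**(b)** There is an explicit sequence of $(n,d,\lambda)$-graphs with $\lambda=O(\sqrt d)$ and $\lambda=O(p^{\kappa_k}n)$ for which this fails. Each has a subgraph $G$ and disjoint sets $U_i$ of size $\lfloor n/k\rfloor$ such that every $(U_i,U_{i+1})$ is $(o(1),p)$-regular of $p$-density $\frac12+o(1)$, but $G$ has only $o(p^kn^k)$ canonical $k$-cycles.

**Theorem 2 (removal).** Let $k\ge3$ be odd.

**(a)** For every $\gamma>0$ there are $\delta,c>0$ with the following property. In an $(n,d,\lambda)$-graph with $\lambda\le cp^{\kappa_k}n$, every subgraph with at most $\delta p^kn^k$ copies of $C_k$ can be made $C_k$-free by deleting at most $\gamma pn^2$ edges.

**(b)** The graphs of Theorem 1(b) have subgraphs with $o(p^kn^k)$ copies of $C_k$ from which at least $(\frac18-o(1))pn^2$ edges must be deleted to destroy all copies.

The case $k=3$ of Theorem 2(b) answers [7, Problem 3.3] in the negative: triangle removal can fail in optimally pseudorandom graphs of degree $\Theta(n^{4/5})$. The next theorem answers the stability question, also in the negative.

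**Theorem 3 (stability).** There are explicit $(n,d,\lambda)$-graphs $\Gamma'$ with $d=\Theta(n^{4/5})$ and $\lambda=O(\sqrt d)=O(p^3n)$ that have a triangle-free subgraph $G'$ with $(\frac12+o(1))e(\Gamma')$ edges, such that every bipartite subgraph of $G'$ has at most $(\frac12+o(1))e(G')$ edges.

It is also shown in [16] that if all nontrivial Fourier coefficients $\sum_{x\in S}e^{2\pi i ax/N}$ of a set $S$ are $o(|S|^3/N^2)$, then every subset of $S$ without a nontrivial three-term progression has size $o(|S|)$. The case $\sigma=4/5$ below shows that this is optimal up to a factor $N^{o(1)}$.

**Theorem 4 (Roth).** Fix $\sigma\in[2/5,4/5]$. For infinitely many odd $N$ there is $S\subseteq\mathbb Z_N$ of size $N^{\sigma+o(1)}$ whose nontrivial Fourier coefficients are $O(|S|^{1/2}\log^6N)$, and which has a subset of size at least $|S|/100$ with no nontrivial three-term progression.

Conlon [7] suggests the removal problem as a first step towards progressions in primes of the form $x^2+y^4$. The case $\sigma=3/4$ shows that Fourier uniformity alone cannot give a relative Roth theorem at that density.

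For $K_t$, the exponent $t$ suffices [8]. Known $K_t$-free graphs reach the exponent $3$ for $t=4$, by a recent result of Han, Ihringer and Van Maldeghem [13], and the exponent $t/2$ in general [6]. A classical family of graphs narrows the gap for removal to one unit.

**Proposition 5.** For every $t\ge3$, the $K_t$-removal lemma fails in a sequence of $(n,d,\lambda)$-graphs with $\lambda=O(p^{t-1}n)$.

Our last result concerns the random setting. Let $m_2(H)$ be the maximum of $(e(F)-1)/(v(F)-2)$ over subgraphs $F\subseteq H$ with at least three vertices.

**Theorem 6 (the Gerke–Marciniszyn–Steger conjecture).** Let $H$ have at least two edges, and let $\beta,\delta\in(0,1)$. There are $\varepsilon,C>0$ such that the following holds whenever $CN^{2-1/m_2(H)}\le m\le N^2$. Put $p=m/N^2$ and fix disjoint $N$-sets $V_x$, $x\in V(H)$. Consider the graphs obtained by placing an $(\varepsilon,p)$-regular pair with $m$ edges on $(V_x,V_y)$ for each $xy\in E(H)$. At most
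$$\beta^m\binom{N^2}{m}^{e(H)}$$
of them have fewer than $(1-\delta)N^{v(H)}p^{e(H)}$ canonical copies of $H$.

This was known for $K_3$ [12] and $K_4$ [21]. The counting lemma for subgraphs of a typical random graph is proved in [10] for strictly balanced $H$ and in [1] for all $H$. Nenadov [19] mentions an unpublished paper of his on the strong counting KŁR conjecture. We have not seen it and claim no priority over it.

## 2. The construction

We use Cayley graphs built from the moment curve, in the tradition of [2, 3, 17]. The new point is that the dimension is one less than is needed to exclude nondegenerate $k$-cycles. Such cycles then exist in abundance, but they obey a parity law.

Let $q\equiv1\pmod 4$ be a large prime power. Put $r=2$ if $k$ is odd and $r=1$ if $k$ is even, so that $rk$ is even. Let $E=\mathbb F_{q^r}$, with trace $\operatorname{Tr}$ and norm $\operatorname{Nm}$ to $\mathbb F_q$. Its quadratic character is $\chi(w)=\operatorname{Nm}(w)^{(q-1)/2}$.

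If $r=1$, let $\mathcal A=\mathbb F_q$. If $r=2$, let $\mathcal A$ contain one element from each conjugate pair in $E\setminus\mathbb F_q$. For $w\in E$ and $\alpha\in\mathcal A$, define
$$s(w,\alpha)=\big(\operatorname{Tr}(w),\operatorname{Tr}(w\alpha),\dots,\operatorname{Tr}(w\alpha^{rk-2})\big)\in V:=\mathbb F_q^{\,rk-1}.$$

**Lemma 7.** Let $\alpha_1,\dots,\alpha_l\in\mathcal A$ be distinct, and suppose that $\sum_{j=1}^l s(w_j,\alpha_j)=0$.

1. If $l<k$, then every $w_j$ is zero.
2. If $l=k$ and every $w_j$ is nonzero, then $\prod_j\chi(w_j)=(-1)^k$.

*Proof.* List the conjugates of the pairs $(w_j,\alpha_j)$ as $(u_i,\beta_i)$, $1\le i\le rl$. The $\beta_i$ are distinct, and the hypothesis says that
$$\sum_i u_i\beta_i^a=0\qquad(0\le a\le rk-2).$$
If $l<k$, this Vandermonde system has only the zero solution.

Let $l=k$ and $F(X)=\prod_i(X-\beta_i)$. The solution space is now one-dimensional. By Lagrange interpolation, $\sum_i\beta_i^a/F'(\beta_i)$ equals $0$ for $a\le rk-2$ and equals $1$ for $a=rk-1$. Hence $u_i=z/F'(\beta_i)$, where
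$$z=\sum_iu_i\beta_i^{rk-1}=\sum_j\operatorname{Tr}(w_j\alpha_j^{rk-1})\in\mathbb F_q^*.$$
With $\Delta=\prod_{i<i'}(\beta_i-\beta_{i'})$, we obtain
$$\prod_j\operatorname{Nm}(w_j)=\prod_iu_i=\pm z^{rk}\Delta^{-2}.$$
Both $-1$ and $z^{rk}$ are squares in $\mathbb F_q$. Raising to the power $(q-1)/2$ therefore gives $\prod_j\chi(w_j)=\Delta/\Delta^q$.

As in Stickelberger's parity theorem, this is the sign of the Frobenius permutation of the $\beta_i$. That permutation is the identity if $k$ is even, and a product of $k$ transpositions if $k$ is odd. ∎

By part 1, the map $s$ is injective on $E^*\times\mathcal A$. Let $\Gamma$ be the Cayley graph on $V$ generated by its image. Let $G^+$ and $G^-$ be the subgraphs generated by the elements with $\chi(w)=1$ and $\chi(w)=-1$, respectively. These graphs are undirected because $\chi(-1)=1$. The parameters of $\Gamma$ are
$$n=q^{rk-1},\qquad d=|\mathcal A|(q^r-1)=\Theta(q^{2r}),\qquad p=\Theta\big(q^{-(r(k-2)-1)}\big),$$
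and $G^\pm$ are $d/2$-regular.

**Lemma 8.** The nontrivial eigenvalues of $\Gamma$ have absolute value at most $kq^r$. Those of $G^\pm$ are $O(q^{3r/2})=o(d)$.

*Proof.* Let $\psi$ be the canonical additive character of $E$. The characters of $V$ are indexed by the polynomials $\xi\in\mathbb F_q[X]$ of degree at most $rk-2$. The character indexed by $\xi$ takes the value $\psi(w\xi(\alpha))$ at $s(w,\alpha)$. The corresponding eigenvalue of $\Gamma$ is
$$\sum_{\alpha\in\mathcal A}\sum_{w\ne0}\psi(w\xi(\alpha))=q^r\,\big|\{\alpha\in\mathcal A:\xi(\alpha)=0\}\big|-|\mathcal A|.$$
A nonzero $\xi$ has fewer than $k$ roots in $\mathcal A$, which proves the first claim.

For $G^\pm$, insert the factor $(1\pm\chi(w))/2$. Each Gauss sum $\sum_w\chi(w)\psi(w\xi(\alpha))$ has absolute value at most $q^{r/2}$, which proves the second claim. ∎

So $\Gamma$ has $\lambda=O(\sqrt d)$. Since $\kappa_k-1=r/(r(k-2)-1)$, it also has $\lambda/d=O(q^{-r})=O(p^{\kappa_k-1})$, that is, $\lambda=O(p^{\kappa_k}n)$.

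Call a closed $k$-walk with steps $s(w_j,\alpha_j)$ *degenerate* if the $\alpha_j$ are not all distinct. For such a walk, Lemma 7(1) gives
$$\sum_{j:\,\alpha_j=\alpha}w_j=0\quad\text{for every }\alpha\in\mathcal A. \tag{1}$$
Suppose the $\alpha_j$ take $l$ distinct values in a prescribed pattern. Then there are at most $|\mathcal A|^lq^{r(k-l)}\le q^{rk}$ choices of steps. Since $p^kn^k=d^k=\Theta(q^{2rk})$, the number of degenerate closed $k$-walks is
$$O(nq^{rk})=O(p^kn^k/q). \tag{2}$$

**Proof of Theorem 1(b).** Choose any disjoint sets $U_1,\dots,U_k$ of size $\lfloor n/k\rfloor$. Between consecutive sets keep the edges of $G^+$, except that for even $k$ we keep the edges of $G^-$ between $U_k$ and $U_1$. By Lemma 8, the graphs $G^\pm$ are $(p/2,o(pn))$-jumbled. So all these pairs are $(o(1),p)$-regular of $p$-density $\frac12+o(1)$.

Along a canonical cycle we have $\prod_j\chi(w_j)=-(-1)^k$. By Lemma 7(2), every canonical cycle is degenerate. Now apply (2). ∎

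**Proof of Theorem 2(b).** For odd $k$, every $k$-cycle of $G^+$ is degenerate, so there are $o(p^kn^k)$ of them.

Every element of $\mathbb F_q^*$ is a square in $E=\mathbb F_{q^2}$. Hence the generating set of $G^+$ is closed under nonzero scalars, and the edges of $G^+$ decompose into copies of $K_q$ supported on affine lines. By the Erdős–Stone theorem, a $C_k$-free subgraph omits at least a $\frac12-o(1)$ fraction of the edges of each copy. Finally, $e(G^+)=pn^2/4$. ∎

Blowing up the vertices preserves $p$, $\lambda/n$ and both failures. So the exponents are also sharp at larger densities $p=o(1)$.

**Proof of Theorem 3.** Take $k=3$, and let $q$ be a power of $5$. We remove the degenerate triangles by a trace condition, as in Kopparty's construction [17]. Let $\operatorname{tr}:E\to\mathbb F_5$ be the absolute trace. Let $\Gamma'$ be generated by the elements $s(w,\alpha)$ with $\operatorname{tr}(w\alpha^5)=\pm1$, and put $G'=\Gamma'\cap G^+$. Then $n=q^5$, and $\Gamma'$ has degree $d=\frac25q^2\binom q2$.

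The indicator of the trace condition is $\sum_{j\in\mathbb F_5}b_j\psi(jw\alpha^5)$, where $|b_j|\le\frac25$. For $\xi\neq0$, the eigenvalue of $\Gamma'$ is therefore
$$q^2\sum_{j\in\mathbb F_5}b_j\,\big|\{\alpha\in\mathcal A:\xi(\alpha)+j\alpha^5=0\}\big|.$$
Each polynomial $\xi+jX^5$ is nonzero and has degree at most $5$, so it has at most two roots in $\mathcal A$. Thus $\lambda\le4q^2$.

The same character sum with the factor $\chi(w)$ inserted is $O(q^3)$ for every $\xi$, including $\xi=0$, by the Gauss sum bound. Hence $G'$ has degree $d/2+O(q^3)$, and its nontrivial eigenvalues are $O(q^3)=o(d)$. This gives the claims about its size and its bipartite subgraphs.

A triangle of $G'$ must be degenerate. By (1), its three steps have the same $\alpha$ and satisfy $w_1+w_2+w_3=0$. This gives $\pm1\pm1\pm1=0$ in $\mathbb F_5$, which is impossible. ∎

## 3. The matching counting lemma

**Proof of Theorem 1(a).** Give each $U_i$ the uniform probability measure. A kernel $u$ on $U_i\times U_j$ acts by $(u\phi)(x)=\mathbb E_yu(x,y)\phi(y)$, and products of kernels denote compositions. We write $\|u\|_{\rm op}$ for the operator norm and $\|u\|_{S^m}$ for the $\ell^m$ norm of the singular values. Thus $\|u\|_{S^2}^2=\mathbb E_{x,y}u(x,y)^2$. Constants $C$ depend only on $k$ and $\eta$.

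Let $\nu$ be $p^{-1}$ times the adjacency function of the host graph. On every $U_i\times U_j$,
$$\|\nu-1\|_{\rm op}\le\theta:=\frac{\lambda}{\eta pn}\le\frac c\eta\,p^{\kappa_k-1}.$$
Call a kernel $u$ *admissible* if $|u|\le\nu+2$ pointwise. Put
$$M_j=1+\frac{\theta^{2j-2}}p,\qquad a=\Big\lfloor\frac{k-1}2\Big\rfloor,\qquad b=\Big\lceil\frac{k-1}2\Big\rceil,\qquad\tau=\theta M_aM_b.$$
For odd $k$ we have $\tau\le2\theta+2\theta^{2k-5}/p^2$. For even $k$ we have $\tau=(\theta+\theta^{k-3}/p)(1+\theta^{k-2}/p)$. In both cases the definition of $\kappa_k$ gives $\tau\le4c/\eta$ when $c\le\eta$. So $\tau$ is as small as we wish, and we assume $\tau\le1/3$. Note that $\theta\le\tau$ and $\theta^{2k-4}/p\le\tau$. Set $m=2k-2$.

*Step 1. Every row and column of a product of $j\le m$ admissible kernels has squared $L^2$ norm at most $CM_j$.*

A row or column of one admissible kernel has $L^1$ norm at most $C$ and supremum at most $3/p$. This proves the case $j=1$. Since $\nu+2=3+(\nu-1)$, every admissible $u$ satisfies
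$$\|u\phi\|_1\le C\|\phi\|_1,\qquad\|u\phi\|_2\le3\|\phi\|_1+\theta\|\phi\|_2.$$
Iterating proves the claim for columns, and transposing proves it for rows.

*Step 2. If $k\le j\le m$ and $u_1,\dots,u_j$ are admissible kernels forming a closed chain, then*
$$|\operatorname{tr}(u_1\cdots u_j)|\le4\|u_2\cdots u_j\|_{S^2}+C\sqrt\tau. \tag{3}$$

We use a Cauchy–Schwarz argument in the spirit of densification [8, 9], applied to whole paths. Write $K=u_2\cdots u_j=K_1K_2$, where $K_1$ has $a$ factors and $K_2$ has at least $b$ factors. Since $\mathbb E(\nu+2)\le4$,
$$|\operatorname{tr}(u_1K)|^2\le4\,\mathbb E_{x,y}(\nu(x,y)+2)K(x,y)^2=12\|K\|_{S^2}^2+4\,\mathbb E_{x,y}(\nu(x,y)-1)K(x,y)^2.$$
The last expectation equals
$$\mathbb E_{z,z'}\mathbb E_{x,y}(\nu(x,y)-1)\cdot K_1(x,z)K_1(x,z')\cdot K_2(z,y)K_2(z',y).$$
Apply the bound on $\|\nu-1\|_{\rm op}$ for fixed $z,z'$, and then Cauchy–Schwarz in $(z,z')$. The expectation is at most
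$$\theta\,\big(\mathbb E_x\|K_1(x,\cdot)\|_2^4\big)^{1/2}\big(\mathbb E_y\|K_2(\cdot,y)\|_2^4\big)^{1/2}\le C\theta M_aM_b=C\tau.$$
Here we used Step 1 and the fact that $M_j$ is nonincreasing. This proves (3).

*Step 3. Every admissible $u$ has $\|u\|_{S^m}\le4$.*

As $m$ is even, $\|u\|_{S^m}^m=\operatorname{tr}(uu^*)^{m/2}$ is an average of products of values of $u$. Hence
$$\|u\|_{S^m}\le\|\nu+2\|_{S^m}\le3+\big(\theta^{m-2}\|\nu-1\|_{S^2}^2\big)^{1/m}\le3+(3\theta^{2k-4}/p)^{1/m}\le4.$$

*Step 4. The error kernels are small in $S^m$.*

Let $f_i$ be $p^{-1}$ times the adjacency function of $G$ on $U_i\times U_{i+1}$, and let $h_i=f_i-d_i$. Since $0\le d_i\le1+\theta$, the kernels $f_i$, $d_i$ and $h_i$ are admissible.

For all $X\subseteq U_i$ and $Y\subseteq U_{i+1}$ we have $|\langle1_X,h_i1_Y\rangle|\le\varepsilon_1:=3\varepsilon+\theta$. This follows from regularity if both sets have measure at least $\varepsilon$, and from admissibility otherwise.

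Let $\phi,\phi'$ be unit vectors in $L^2$. Split each into its part of absolute value at most $R$ and a tail, which has $L^1$ norm at most $1/R$. The bounded parts contribute at most $4R^2\varepsilon_1$ to $\langle\phi,h_i\phi'\rangle$. By admissibility, the terms involving a tail contribute at most $2(3/R+\theta)$. Taking $R=\varepsilon_1^{-1/3}$ gives
$$\|h_i\|_{\rm op}\le10\varepsilon_1^{1/3}+2\theta.$$
Now apply (3) to the chain $h_i,h_i^*,\dots,h_i,h_i^*$ of length $m$, and use Step 3:
$$\|h_i\|_{S^m}^m\le4\|h_i\|_{S^{2m-2}}^{m-1}+C\sqrt\tau\le4^{1+m/2}\|h_i\|_{\rm op}^{(m-2)/2}+C\sqrt\tau. \tag{4}$$

*Step 5. Conclusion.*

The number of canonical cycles is $p^k\prod_i|U_i|\cdot\operatorname{tr}(f_1\cdots f_k)$, and
$$\operatorname{tr}(f_1\cdots f_k)-d_1\cdots d_k=\sum_{i=1}^k\operatorname{tr}(f_1\cdots f_{i-1}h_id_{i+1}\cdots d_k).$$
Rotate the $i$-th trace so that $h_i$ is not its first factor. By (3), Hölder's inequality for Schatten norms and Step 3, this trace has absolute value at most $4^{k-1}\|h_i\|_{S^m}+C\sqrt\tau$. By (4), the total is at most $\delta$ if we first choose $\varepsilon=\varepsilon(k,\delta)$ and then $c=c(k,\delta,\eta)$ small enough. ∎

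**Proof of Theorem 2(a).** We use the sparse regularity lemma of Kohayakawa and Rödl [15]. For every $\varepsilon'>0$ it provides $M$ and $\eta'>0$ with the following property. If a large graph has $p$-density at most $2$ between all disjoint sets of size at least $\eta'n$, then it has an equipartition into $l$ parts, $1/\varepsilon'\le l\le M$, in which all but $\varepsilon'l^2$ pairs are $(\varepsilon',p)$-regular.

Take $\varepsilon$ from Theorem 1(a) for the error $\frac12(\gamma/4)^k$. Choose $\varepsilon'$ small in terms of $\varepsilon$, $\gamma$ and $k$. For small $c$, the number $n$ is large and jumbledness lets us apply the lemma to the given subgraph $G$. Delete the edges inside parts, in irregular pairs, and in pairs of $p$-density below $\gamma/2$. By jumbledness this deletes at most $(\gamma/4+O(\varepsilon'))pn^2\le\gamma pn^2$ edges.

Suppose a $k$-cycle survives. Choose disjoint sets $U_i$ of size $\lfloor n/(2kl)\rfloor$, with $U_i$ inside the part containing the $i$-th vertex of the cycle. Consecutive pairs are $(\varepsilon,p)$-regular of $p$-density at least $\gamma/4$. Theorem 1(a), with $\eta=1/(4kM)$, gives at least $\frac12(\gamma\eta/4)^kp^kn^k$ copies of $C_k$ in $G$. This is a contradiction for small $\delta$. ∎

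*Remark.* These proofs use only that the host has maximum degree $O(pn)$ and that its adjacency matrix $A$ satisfies $\|A-pJ\|\le\lambda$, where $J$ is the all-ones matrix. In a $(p,\beta)$-jumbled graph, the vertices of degree above $2pn$ meet at most $2\beta^2/p$ edges. After deleting them, the lemma of Bilu and Linial [5] gives $\lambda=O(\beta\log(pn/\beta))$. So Theorem 2(a) holds for jumbled graphs when $\beta\le cp^{\kappa_k}n/\log(2/p)$, and $\kappa_k$ is the sharp exponent there too.

## 4. Roth's theorem and larger cliques

**Proof of Theorem 4.** Use the construction of Section 2 with $k=3$ and a prime $q\equiv1\pmod4$. By Behrend's theorem [4], the group $E\cong\mathbb F_q^2$ has a progression-free subset of size $q^{2-o(1)}$. Let $B$ be a nonempty subset of it of size $b=q^{5\sigma-2+o(1)}$.

Independently for each $\alpha\in\mathcal A$, put $B_\alpha=u_\alpha B+v_\alpha$, where $u_\alpha\in E^*$ and $v_\alpha\in E$ are uniform. Define
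$$S_0=\{s(w,\alpha):\alpha\in\mathcal A,\ w\in B_\alpha\setminus\{0\}\},\qquad A_0=\{s(w,\alpha)\in S_0:\chi(w)=1\}.$$
With probability $1-o(1)$, at most $b\log q$ of the sets $B_\alpha$ contain $0$, by Markov's inequality. Then $|S_0|=(\frac12+o(1))bq^2$. By Chebyshev's inequality, we also have $|A_0|=(\frac12+o(1))|S_0|$ with probability $1-o(1)$.

*Fourier coefficients.* Fix $\xi\ne0$ and put $X_\alpha=\sum_{w\in B_\alpha}\psi(w\xi(\alpha))$. These variables are independent, and $|X_\alpha|\le b\le q\sqrt b$. For all but at most two $\alpha$ we have $\xi(\alpha)\neq0$. For these $\alpha$, we have $\mathbb EX_\alpha=0$, and Parseval's identity gives
$$\mathbb E|X_\alpha|^2=\frac{q^2b-b^2}{q^2-1}\le b.$$
By Bernstein's inequality, $\sum_\alpha X_\alpha=O(q\sqrt b\log q)$ with probability at least $1-q^{-6}$. There are $q^5$ choices of $\xi$. So we may fix an outcome in which the size estimates hold and all nontrivial Fourier coefficients of $S_0$ are $O(|S_0|^{1/2}\log q)$.

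*Progressions.* Suppose that $x-2y+z=0$ with $x,y,z\in A_0$. Since $-2$ is a square in $E$, the elements $x,-2y,z$ are the steps of a closed $3$-walk in $G^+$. This walk is degenerate. By (1), the elements $x,y,z$ come from a progression in a single set $B_\alpha$. Hence $x=y=z$.

*Passing to $\mathbb Z_N$.* Put $N=q^5$. Define the bijection $\iota:\mathbb F_q^5\to\mathbb Z_N$ by $\iota(x)=\sum_ix_iq^i$, with digits $x_i\in\{0,\dots,q-1\}$, and let $S=\iota(S_0)$.

A nontrivial character of $\mathbb Z_N$ pulls back to a function of mean zero of the form $\prod_je^{2\pi i\vartheta_jx_j}$. By the geometric series bound, the Fourier expansion of each factor on $\mathbb F_q$ has coefficients of total absolute value $O(\log q)$. So the nontrivial Fourier coefficients of $S$ are $O(|S|^{1/2}\log^6q)$.

Finally, split the range of each digit into two intervals of diameter less than $q/2$. One of the $32$ resulting boxes contains at least $|S|/100$ points of $A_0$. Within a box we have $|x_i-2y_i+z_i|<q$. So $\iota(x)+\iota(z)=2\iota(y)$ forces $x_i+z_i=2y_i$ successively for $i=0,\dots,4$. The image of these points is therefore progression-free. ∎

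**Proof of Proposition 5.** Let $q$ be odd and let $Q$ be a nondegenerate elliptic quadratic form on $\mathbb F_q^{2t-2}$. Join distinct $x,y$ if $Q(x-y)=0$. Write $1_{Q=0}=q^{-1}\sum_{a\in\mathbb F_q}\psi(aQ)$ for a nontrivial additive character $\psi$ of $\mathbb F_q$. For $a\neq0$, the resulting Gauss sums have absolute value $q^{t-1}$. This gives $p=(1+o(1))/q$ and $\lambda\le q^{t-1}=O(p^{t-1}n)$.

The $t-1$ differences from one vertex of a $K_t$ span a totally singular subspace. It is classical that the maximal totally singular subspaces have dimension $t-2$, and that there are $\prod_{i=2}^{t-1}(q^i+1)$ of them. So the number of copies of $K_t$ is
$$O\big(n\,q^{\binom t2-1}q^{(t-1)(t-2)}\big)=O\big(p^{\binom t2}n^t/q\big).$$
The edges decompose into copies of $K_q$ on affine lines. By Turán's theorem, destroying all copies of $K_t$ requires deleting at least a $\frac1{t-1}-o(1)$ fraction of the edges. ∎

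For $t\ge4$, the exact exponent for $K_t$ remains open. It lies in $[t-1,t]$.

## 5. Proof of Theorem 6

The idea is to expose a few edges of a random counterexample, so that the next few edges look almost independent. Conditioning to reduce correlations is known as correlation rounding [20], and Kozma and Samotij [18] used a related entropy argument for lower tails. We write $\mathrm H$ for entropy and $D(\cdot\|\cdot)$ for relative entropy.

Put $h=e(H)$, $v=v(H)$, and
$$B=h+\log(1/\beta),\qquad\zeta=\frac{\delta}{20h},\qquad L=e^{(6B+1)/\zeta}.$$
Choose an integer $K$ large in terms of these constants, set $\varepsilon=1/K$, and then choose $C$ large. Let
$$\ell=\lfloor m/(hK^2)\rfloor,\qquad s=h\ell,\qquad\rho=\ell/N^2,\qquad W=N^v\rho^h.$$
Since $m_2(H)\ge\frac12$, a large $C$ makes $\ell$ as large as we wish and ensures $\rho\ge N^{-1/m_2(H)}$. Also $\rho\le K^{-2}$.

Suppose, for a contradiction, that more than $\beta^m\binom{N^2}m^h$ of the graphs have too few canonical copies.

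*Step 1. An almost independent block.*

Choose one such graph $G$ uniformly at random. Independently for each $e\in E(H)$, list the edges of the corresponding pair in uniformly random order as $Z_{1,e},\dots,Z_{m,e}$. Then $Z_i=(Z_{i,e})_e$ takes values in a set $\Omega$ of size $N^{2h}$. The sequence $(Z_1,\dots,Z_m)$ is exchangeable. Since $m!\binom{N^2}m\ge N^{2m}\exp(-m)$, it is uniform on a set of size at least $\exp(-Bm)|\Omega|^m$.

For $0\le i<m$, put
$$a_i=\log|\Omega|-\mathrm H(Z_{i+1}\mid Z_1,\dots,Z_i).$$
These numbers are nonnegative and sum to at most $Bm$. By exchangeability they are nondecreasing. So $a_i\le2B$ for $i\le m/2$. As $Ks\le m/K$, some $t\in\{0,s,\dots,(K-1)s\}$ satisfies $a_{t+s}-a_t\le2B/K$.

Condition on $T=(Z_1,\dots,Z_t)$. Let $P$ be the conditional law of $(Z_{t+1},\dots,Z_{t+s})$, and let $\mu$ be its common marginal. Then
$$\mathbb E_TD(P\|\mu^{\otimes s})=\sum_{j=0}^{s-1}(a_{t+j}-a_t)\le\frac{2Bs}K,\qquad\mathbb E_TD(\mu\|\mathrm{unif})=a_t\le2B.$$
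By Markov's inequality, we can fix a value of $T$ for which
$$D(P\|\mu^{\otimes s})\le6Bs/K,\qquad D(\mu\|\mathrm{unif})\le6B. \tag{5}$$

*Step 2. The marginals contain many copies of $H$.*

For $e=xy\in E(H)$, let $\mu_e$ be the marginal of $\mu$ on $V_x\times V_y$. Given $G$ and $T$, the edge $Z_{t+1,e}$ is uniform among the $m-t$ unexposed edges of its pair. Regularity and $t\le m/K$ therefore give
$$\mu_e(X\times Y)\ge|X||Y|/N^2-2/K$$
for all $X\subseteq V_x$ and $Y\subseteq V_y$. The complement of a rectangle is a disjoint union of two rectangles, so
$$\mu_e(X\times Y)\le|X||Y|/N^2+4/K. \tag{6}$$

Let $g_e$ equal $N^2\mu_e$ where this is at most $L$, and $0$ elsewhere. Expectations in the rest of this step are uniform. By (5), $D(\mu_e\|\mathrm{unif})\le6B$. Since $z\log z\ge-1$, the discarded mass is at most $(6B+1)/\log L=\zeta$. Thus $\mathbb Eg_e\ge1-\zeta$.

Apply the weak regularity lemma [11] to $g_e$. It partitions $V_x$ and $V_y$ into at most $M=M(L,\zeta,h)$ parts each, so that the function $\bar g_e$ of cell averages satisfies $|\mathbb E(g_e-\bar g_e)1_{X\times Y}|\le\zeta L^{-h}$ for all $X,Y$. Applying (6) to each cell gives $\mathbb E(\bar g_e-1)_+\le4M^2/K\le\zeta$. Hence $\mathbb E\min(\bar g_e,1)\ge1-2\zeta$.

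Now average over uniform vertices $z_x\in V_x$. Replacing one factor $g_e$ by $\bar g_e$ changes the average below by at most $\zeta$. Also $\prod_iy_i\ge1-\sum_i(1-y_i)$ for $y_i\in[0,1]$. Therefore
$$\mathbb E\prod_{xy\in E(H)}g_{xy}(z_x,z_y)\ \ge\ \mathbb E\prod_{xy\in E(H)}\min\big(\bar g_{xy}(z_x,z_y),1\big)-h\zeta\ \ge\ 1-3h\zeta. \tag{7}$$

*Step 3. An event that is very unlikely under $\mu^{\otimes s}$.*

Split $\{t+1,\dots,t+s\}$ into sets $I_e$ of size $\ell$, one for each $e\in E(H)$. Let $R$ be the graph with edges $Z_{i,e}$, $i\in I_e$. Let $\mathcal E$ be the event that $R$ has fewer than $(1-\delta/2)W$ canonical copies of $H$.

Under $\mu^{\otimes s}$, the graph $R$ consists of $\ell$ independent samples from each $\mu_e$, independently over $e$. Replace these sample sizes by independent Poisson variables of mean $(1-\zeta)\ell$. With probability at least $1-h\exp(-\zeta^2\ell/2)$, none of them exceeds $\ell$, and then the new graph is contained in $R$.

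The new graph has independent edges. Since $\rho L\le\zeta$, an edge $z$ of the pair $e$ appears with probability
$$1-\exp\big(-(1-\zeta)\ell\mu_e(z)\big)\ge(1-2\zeta)\rho g_e(z).$$
Thin the graph so that equality holds, and let $Y$ count its canonical copies of $H$. By (7), $\mathbb EY\ge(1-5h\zeta)W=(1-\delta/4)W$.

Janson's inequality [14] states that $\Pr(Y\le\mathbb EY-u)\le\exp(-u^2/(2\bar\Delta))$. Here $\bar\Delta$ is the expected number of ordered pairs of copies, possibly equal, that share an edge. For nonempty $F\subseteq E(H)$ spanning $v(F)$ vertices, the bound $\rho\ge N^{-1/m_2(H)}$ gives $N^{v(F)}\rho^{|F|}\ge N^2\rho=\ell$. Thus
$$\bar\Delta\le\sum_{\emptyset\ne F\subseteq E(H)}N^{2v-v(F)}(L\rho)^{2h-|F|}\le2^hL^{2h}W^2/\ell.$$
Taking $u=\delta W/4$, we conclude that
$$\mu^{\otimes s}(\mathcal E)\le(h+1)\exp(-c_0\ell), \tag{8}$$
where $c_0=c_0(H,\beta,\delta)>0$ does not depend on $K$.

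*Step 4. The same event is not unlikely under $P$.*

Given $G$ and $T$, the graph $R$ consists of a uniform $\ell$-subset of the unexposed edges in each pair, chosen independently. Since $G$ has too few copies, the expected number of canonical copies in $R$ is at most
$$(1-\delta)N^v\Big(\frac m{N^2}\Big)^h\Big(\frac\ell{m-t}\Big)^h\le(1-\delta)(1-1/K)^{-h}W\le(1-3\delta/4)W.$$
Markov's inequality gives $P(\mathcal E)\ge\delta/4$.

By data processing, $D(P\|Q)\ge P(\mathcal E)\log(1/Q(\mathcal E))-\log2$ for every law $Q$. Together with (5) and (8), this gives
$$\frac{6Bh\ell}K\ge\frac\delta4\big(c_0\ell-\log(h+1)\big)-\log2.$$
This is false when $K>48Bh/(\delta c_0)$ and $\ell$ is large. The contradiction proves Theorem 6. ∎
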